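\documentclass[twoside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\Uin}{U_{\mathrm{in}}}
\newcommand{\Uout}{U_{\mathrm{out}}}

\begin{document}

\title[Type II singularities without translating solitons]{Type II singularities\\ without translating solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
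\keywords{Mean curvature flow, Type II singularities, translating solitons, eternal solutions, self-similarity, maximum principles.}

\begin{abstract}
It is a long-standing question whether the eternal solutions obtained by blowing up a mean curvature flow at a Type II singularity must be translating solitons. We show that the answer is no. For every $n\geq 4$ we construct a smoothly embedded $n$-sphere in $\R^{n+1}$ whose first singularity is a single point of Type II, at which no blow-up limit other than a hyperplane is a translating soliton or a minimal hypersurface.

We also determine the blow-up limits of these flows. Up to translation and scaling exactly one of them is smooth, eternal and nonflat. It is the product of $\R^{n-3}$ with a neck in $\R^4$ which shrinks, narrowly avoids pinching, and opens up again. In particular, blow-up limits of closed embedded flows need not be self-similar.
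\end{abstract}

\maketitle

\section{Introduction}

Let $(M_t)_{t<T}$ be a mean curvature flow of closed hypersurfaces in $\R^{n+1}$ with first singular time $T$. The singularity is of \emph{Type II} if $(T-t)\max_{M_t}|A|^2$ is unbounded. By a \emph{blow-up limit} we mean any limit, as Brakke flows, of
\begin{equation}\label{rescale}
t\longmapsto r_i^{-1}\big(M_{t_i+r_i^2t}-p_i\big),\qquad p_i\in M_{t_i},\quad t_i\to T,\quad r_i\to0 .
\end{equation}
We call it a \emph{Type II blow-up} if it is smooth, nonflat and eternal, meaning that $(T-t_i)/r_i^2\to\infty$ and that it is a smooth hypersurface for every $t\in\R$. Hamilton's point selection produces such a limit at every Type II singularity (see \cite[Chapter 4]{Man}).

The standard expectation is that these limits move by translation, and much of the interest in translating solitons (``translators'') comes from it. For Hamilton's blow-ups it is a theorem of Altschuler in the case of curves \cite{Alt}. For mean convex hypersurfaces it is a theorem of Huisken and Sinestrari \cite{HS1,HS2}, which uses Hamilton's Harnack inequality \cite{Ham}. Near a multiplicity one cylindrical singularity it holds with no sign condition on the curvature, by Choi, Haslhofer and Hershkovits in $\R^3$ \cite{CHH2} and by Bamler and Lai in all dimensions \cite{BL}. The classical examples agree with it as well. The degenerate neckpinches of Angenent and Vel\'azquez \cite{AV} are modeled on the bowl soliton. The singularities of Vel\'azquez \cite{Vel,GS} are modeled on minimal hypersurfaces, which are translators of speed zero.

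The general case has remained open. It is discussed in \cite[Chapter 4]{Man}, and Chini and M\o{}ller record it as open in the introduction to their classification of the convex hulls of translators \cite{CM}. A broader problem, emphasized in \cite{CHH1}, is whether all blow-up limits are self-similar. Eternal flows which do not translate are known \cite{BLT,MP}, but to our knowledge none has been shown to arise from a singularity.

We answer both questions in the negative.

\begin{theorem}[Type II Singularities without Translators]\label{main}
For every $n\geq4$ there is a smoothly embedded $n$-sphere in $\R^{n+1}$ whose mean curvature flow has the following properties.
\begin{enumerate}
\item At the first singular time it is singular at exactly one point, and the singularity is of Type II.
\item The only blow-up limits which move by translation, with any velocity including zero, are static hyperplanes.
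\item No Type II blow-up is self-similar.
\end{enumerate}
\end{theorem}

Part (2) says that a nonflat translator cannot be recovered by any other choice of base points and scales. The theorem follows from a description of all blow-up limits in terms of two model flows.

\begin{theorem}[The Models]\label{models}
There are a self-shrinker $\Sigma^3\subseteq\R^4$ and an eternal mean curvature flow $(\cE_t)_{t\in\R}$ in $\R^4$, both smooth, properly embedded and diffeomorphic to $\mathbb S^1\times\R^2$, such that $|t|^{-1/2}\cE_t\to\Sigma$ as $t\to-\infty$ and
\begin{equation}\label{curvE}
C^{-1}\leq(1+|t|)^{1/2}\sup_{\cE_t}|A|\leq C\qquad\text{for all }t\in\R.
\end{equation}
\end{theorem}

\begin{theorem}[Classification of the Blow-up Limits]\label{classification}
There are constants $\lambda>1$ and $\alpha_0>\frac12$ with the following property. Let $n\geq4$, and let $\alpha\in(\frac12,\alpha_0)$ be such that $\lambda\alpha$ is rational. Then there is a smoothly embedded $n$-sphere in $\R^{n+1}$ whose flow is singular at exactly one point at its first singular time $T$, and satisfies
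\[
C^{-1}(T-t)^{-\alpha}\leq\max_{M_t}|A|\leq C(T-t)^{-\alpha}.
\]
Up to a translation in space and time and a parabolic rescaling, each of its blow-up limits is exactly one of the following.
\begin{enumerate}
\item A static hyperplane of multiplicity one.
\item A flow which equals $\sqrt{-t}\,\Sigma\times\R^{n-3}$ for all $t<0$.
\item The eternal flow $\cE_t\times\R^{n-3}$, $t\in\R$.
\end{enumerate}
All three cases occur.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Take any flow from Theorem \ref{classification}. It is of Type II since $\alpha>\frac12$. On a translator $\sup|A|$ does not depend on time, so the flows in Cases (2) and (3) are not translators. The flows in Case (2) become singular as $t\nearrow0$, so every Type II blow-up belongs to Case (3). If a flow moves by a one-parameter group of translations, rotations and dilations, then $\sup|A|$ is constant or a multiple of $|t-t_*|^{-1/2}$ for some $t_*$. Both alternatives contradict \eqref{curvE}.
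\end{proof}

\begin{remark}
Some restriction on the dimension is needed. For embedded surfaces in $\R^3$, known results combine to show that every Type II blow-up is a bowl soliton. Indeed, rescale by the parabolic distance from $(p_i,t_i)$ to its limit. The base points then subconverge to a singular point, other than the origin, of a tangent flow. By \cite{BK} and \cite{Wan} such a point has the density of the cylinder. So the blow-up has at most the entropy of the cylinder, and \cite{CHH2} applies. We do not settle the case $n=3$, nor that of immersed surfaces in $\R^3$.
\end{remark}

\begin{remark}
Our initial data are found by adjusting finitely many unstable parameters, and we do not expect the singularity to survive a generic perturbation. For recent work on generic singularities see \cite{DHS} and the references there.
\end{remark}

The mechanism is as follows. The flow $\cE_t$ misses the singularity of $\sqrt{-t}\,\Sigma$ by a distance of order one. Over each $y\in\R^{n-3}$ we place a rescaled copy of it, which misses by the distance $|y|^{\alpha k}$ at the time $T-|y|^k$, where $k$ is a large even integer. These near misses accumulate at a true singularity over $y=0$. Since $\alpha>\frac12$, their curvature is much larger than the Type I rate. Since $\alpha k<k-1$, neighboring copies are almost simultaneous when viewed at their own scale. The blow-up is therefore a product, in which no traveling front is visible.

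Several ingredients come from earlier work. Shrinkers with the symmetry of $\Sigma$ were found by Angenent, Ilmanen and Vel\'azquez \cite{AIV} (see also \cite{Ilm}). Flows which lie on one side of a shrinker were studied in general by Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS}, and solutions analogous to $\cE_t$ are known for the semilinear heat equation \cite{FY}. A degenerate dependence of the pinching time on the axial variable is the idea behind \cite{AV}. The topological argument that removes the unstable modes follows \cite{Vel,AV}. It has been used to realize conical shrinkers in closed flows by Stolarski \cite{Sto} and by Lee and Zhao \cite{LZ}; see also \cite{CLSZ} on prescribing tangent flows. The new step is to prescribe the time and the width of the near miss independently, and to control the flow through all of the near misses by a single explicit barrier.

\section{Overview}

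In Section \ref{sec:prelims} we reduce the flow to a scalar equation and list the standard facts about it that we use.

In Section \ref{sec:models} we study the linearized equation on $\Sigma$ and construct $\cE_t$, together with its full asymptotic expansion as $t\to-\infty$. This proves Theorem \ref{models}.

In Section \ref{sec:approx} we build an approximate solution with the behavior described above. In Section \ref{sec:exact} we correct it to an exact closed flow and prove Theorem \ref{classification}.

The Appendix (Section \ref{appendix}) contains the construction of $\Sigma$. We include it because we need a shrinker whose asymptotic cone lies on a specified side of the Clifford cone.

\section{Preliminaries and Notation}\label{sec:prelims}

We write points of $\R^{n+1}$ as $(\xi,z,y)\in\R^2\times\R^2\times\R^{n-3}$, and put $x=(z,y)$ and $d=|x|$. A function of $x$ is \emph{symmetric} if it depends only on $|z|$ and $|y|$. We write $\langle Z\rangle=(1+|Z|^2)^{1/2}$, and $f\approx g$ if $C^{-1}g\leq f\leq Cg$.

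The \emph{graph} of a positive function $U(x,t)$ will mean the hypersurface $\{|\xi|=U(x,t)\}$. It moves by mean curvature if and only if
\begin{equation}\label{pde}
\cP U:=U_t-a^{ij}(DU)U_{ij}+\frac1U=0,\qquad a^{ij}(p)=\delta_{ij}-\frac{p_ip_j}{1+|p|^2}.
\end{equation}
Solutions which do not depend on $y$ describe flows in $\R^4$. The curvature of a graph satisfies
\begin{equation}\label{curv}
\frac{1}{U\sqrt{1+|DU|^2}}\leq|A|\leq\frac1U+|D^2U|.
\end{equation}

If $\cP U=0$ and $\Ub$ is smooth and positive, then $v=U-\Ub$ satisfies
\begin{equation}\label{difference}
v_t-a^{ij}(DU)v_{ij}-b\cdot Dv-\frac{v}{U\Ub}=-\cP\Ub,
\end{equation}
where
\[
b=\Ub_{ij}\int_0^1(D_pa^{ij})(D\Ub+hDv)\,dh,\qquad |b|\leq C(n)|D^2\Ub|.
\]

\begin{lemma}[Interior Estimates]\label{interior}
Suppose that $\cP U=0$, $|DU|\leq C$ and $U\approx r$ on $B_r(x)\times(t-r^2,t]$. Then $|\partial_t^iD^lU|(x,t)\leq C_{il}\,r^{1-2i-l}$ for all $i,l$. The same holds for a solution which starts at a time later than $t-r^2$, if its initial values satisfy $|D^lU|\leq C_lr^{1-l}$ for all $l$.
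\end{lemma}

\begin{proof}
Scale to $r=1$. The equation is then uniformly parabolic with bounded lower order term, and the estimates are standard; see \cite{EH} and \cite[Chapter XII]{Lie}.
\end{proof}

We often combine this with interpolation. If $|f|\leq\varepsilon r$ with $\varepsilon\leq1$, and $|D^4f|\leq Cr^{-3}$ on a ball of radius $r$, then at its center
\begin{equation}\label{interpolation}
|Df|+r|D^2f|\leq C\sqrt\varepsilon.
\end{equation}

We also use the Cauchy problem for \eqref{pde}, with entire initial data that have positive infimum and bounded derivatives of all positive orders. The maximum principle holds in this class. Applied to the differentiated equation it gives
\[
\sup|DU(\cdot,t)|\leq\sup|DU(\cdot,t_0)|\,\exp\int_{t_0}^t(\inf U)^{-2}.
\]
So the solution exists for as long as $\inf U$ stays away from zero.

\begin{lemma}[Pseudolocality]\label{pseudolocality}
Let $M^i$ be closed embedded hypersurfaces with uniformly bounded area ratios, converging smoothly and with multiplicity one in an open set $O\subseteq\R^{n+1}$. Suppose that their flows are smooth on $[0,h_i]$, where $h_i\to0$. Then $M^i_{h_i}$ converges smoothly in $O$ to the same limit.
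\end{lemma}

\begin{proof}
This follows from \cite[Theorem 1.5]{INS} and the interior estimates of \cite{EH}.
\end{proof}

\subsection*{Well-known Examples}
We recall three kinds of solutions of \eqref{pde} which depend only on $r=|z|$ and $t$.
\begin{enumerate}
\item (The cylinder) The function $U=\sqrt{-2t}$.
\item (Minimal hypersurfaces) The Clifford cone $U=r$, and Alencar's smooth minimal hypersurface \cite{Ale}, which is asymptotic to the cone and crosses it infinitely often.
\item (Shrinkers) The function $\sqrt{-t}\,S(r/\sqrt{-t})$ is a solution if and only if
\begin{equation}\label{ode}
\frac{S''}{1+S'^2}+\frac{S'}r-\frac1S=\frac{rS'-S}2.
\end{equation}
\end{enumerate}

The following is proved in the Appendix.

\begin{proposition}\label{shrinker}
Equation \eqref{ode} has a smooth, even, positive solution on $\R$ such that $S'$ and $rS'-S$ are bounded, $rS'-S$ changes sign, and $S(r)/r\to a>1$ as $r\to\infty$.
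\end{proposition}

We fix this solution and regard it as a radial function of $Z\in\R^2$. Let $\Sigma\subseteq\R^4$ be its graph, and put $\sS(z,t)=|t|^{1/2}S(z/|t|^{1/2})$ for $t<0$. Since $\sS\approx(|z|^2+|t|)^{1/2}$, Lemma \ref{interior} gives $|D^lS|\leq C_l\langle Z\rangle^{1-l}$.

\section{An Eternal Flow Which Misses a Singularity}\label{sec:models}

\subsection{The Linearized Equation}
Let $\cJ$ be the linearization of $\cP$ at $\sS$, acting on functions of $(z,t)$. For radial $v$, with $Z=z/|t|^{1/2}$ and $\mu=(1-\nu)/2$, a direct computation gives
\begin{equation}\label{JL}
\cJ\big((\log|t|)^l|t|^{\nu/2}v(Z)\big)=-|t|^{\nu/2-1}\big((\log|t|)^l(L-\mu)v+l(\log|t|)^{l-1}v\big),
\end{equation}
where
\[
Lv=\frac{v''}{1+S'^2}+\Big(\frac1r-\frac r2-\frac{2S'S''}{(1+S'^2)^2}\Big)v'+\Big(\frac12+\frac1{S^2}\Big)v.
\]
The operator $L$ is symmetric with respect to the measure
\[
d\mathfrak m=S\,(1+S'^2)^{-1/2}e^{-(r^2+S^2)/4}\,dZ.
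\]
Its potential is bounded and the weight is Gaussian. So on radial functions it is self-adjoint and bounded above, with discrete spectrum. Let $\lambda$ be its largest eigenvalue and $\varphi>0$ a corresponding eigenfunction.

Since $\cJ(\partial_t\sS)=0$, equation \eqref{JL} shows that $rS'-S$ is an eigenfunction with eigenvalue $1$. It changes sign, and therefore
\[
\lambda>1.
\]

Let $\cS^\nu$ be the space of smooth functions on $\R^2$ such that
\[
|D^lv|\leq C_{l,\varepsilon}\langle Z\rangle^{\nu-l+\varepsilon}\qquad\text{for all }l\geq0\text{ and }\varepsilon>0.
\]
Let $\cH^\nu$ be the space of finite sums of functions $(\log|t|)^l|t|^{\nu/2}v(z/|t|^{1/2})$ with $v\in\cS^\nu$ and $l\geq0$ an integer. We call $\nu$ the degree. Degrees add under multiplication, and $D_z$ lowers the degree by one. Note that $\sS\in\cH^1$, that $1/\sS\in\cH^{-1}$, and that smooth functions of $D\sS$ belong to $\cH^0$.

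\begin{lemma}\label{linear}
The following hold for radial functions.
\begin{itemize}
\item[(i)] If $v$ is in the domain of $L$ and $(L-\mu)v\in\cS^{1-2\mu}$, then $v\in\cS^{1-2\mu}$. Moreover, $\varphi\geq c_\varepsilon\langle Z\rangle^{1-2\lambda-\varepsilon}$ for every $\varepsilon>0$.
\item[(ii)] For every $f\in\cH^{\nu-2}$ there is $h\in\cH^\nu$ with $\cJ h=f$. If $\nu<1-2\lambda$ and $f$ contains no logarithms, then $h$ can be taken to contain none.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $\nu=1-2\mu$ and $f=(L-\mu)v$. Since the spectrum is discrete, the top of the Dirichlet spectrum of $L$ on $\{r>R\}$ tends to $-\infty$ as $R\to\infty$. So for large $R$ the operator $L-\mu$ obeys the maximum principle there, for functions in $H^1(\mathfrak m)$. We have
\[
(L-\mu)r^{\nu\pm\varepsilon}=\big(\mp\tfrac\varepsilon2+O(r^{-2})\big)r^{\nu\pm\varepsilon}.
\]
Comparison with multiples of these functions gives $|v|\leq C_\varepsilon r^{\nu+\varepsilon}$, and also the lower bound for $\varphi$.

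For the derivatives, write the equation for large $r$ as
\[
v''-\Gamma v'=(1+S'^2)\big(f+(\mu-\tfrac12-S^{-2})v\big),
\]
where $\Gamma\geq r/3$ and $|\Gamma^{(i)}|\leq C_ir^{1-i}$. Suppose the claimed bounds hold for $v,\dots,v^{(l)}$. Differentiating $l$ times, we see that $g=v^{(l+1)}$ satisfies $g'-\Gamma g=O(r^{\nu-l+\varepsilon})$. Hence $g=c\exp\int\Gamma+O(r^{\nu-l-1+\varepsilon})$. Since $v^{(l)}$ grows at most polynomially, $c=0$. This completes the induction.

(ii) As $\cS^{\nu-2}\subseteq\cS^\nu$, it suffices to solve $\cJ h=(\log|t|)^l|t|^{\nu/2-1}f_0(Z)$ for $f_0\in\cS^\nu$. Write $f_0=v_1+(L-\mu)v_2$ with $v_1\in\ker(L-\mu)$. By (i), first $v_1$ and then $v_2$ belong to $\cS^\nu$. By \eqref{JL}, the function
\[
-|t|^{\nu/2}\Big(\frac{(\log|t|)^{l+1}}{l+1}v_1+(\log|t|)^lv_2\Big)
\]
solves the equation when $l=0$. For $l>0$ it leaves an error of the same form with $l-1$ in place of $l$, so we conclude by induction. If $\nu<1-2\lambda$, then $\mu>\lambda$ and $v_1=0$.
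\end{proof}

\subsection{Construction of the Eternal Flow}
We first find a formal solution $\sum_{q\geq0}\eta^qe_q(z,t)$ of \eqref{pde}, as a power series in an indeterminate $\eta$, with
\[
e_0=\sS,\qquad e_1=|t|^{1/2-\lambda}\varphi(z/|t|^{1/2}).
\]
For $q\geq2$, the coefficient of $\eta^q$ in the equation reads $\cJ e_q=f_q$. Here $f_q$ is a polynomial in $e_1,\dots,e_{q-1}$ and their spatial derivatives, with coefficients built from $1/\sS$, $D\sS$ and $D^2\sS$. Counting degrees inductively gives $f_q\in\cH^{-1-2q\lambda}$. So Lemma \ref{linear} provides a radial $e_q\in\cH^{1-2q\lambda}$ without logarithms.

These equations express $\partial_te_q$ through spatial derivatives of $e_0,\dots,e_q$. Differentiating them repeatedly in time we get
\begin{equation}\label{timederivatives}
\partial_t^pe_q\in\cH^{1-2p-2q\lambda}\qquad\text{for all }p,q\geq0.
\end{equation}

\begin{proposition}\label{eternal}
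There is a radial solution $E$ of \eqref{pde} on $\R^2\times\R$, and a constant $c_0>0$, such that
\begin{equation}\label{Ebounds}
E\geq2c_0(1+|z|^2+|t|)^{1/2},\qquad|\partial_t^iD^lE|\leq C_{il}(1+|z|^2+|t|)^{(1-2i-l)/2}.
\end{equation}
For every $Q$ there are $C_Q$ and $t_Q$ such that
\begin{equation}\label{Eexpansion}
\Big|E-\sum_{q=0}^Qe_q\Big|\leq C_Q|t|^{1/2-(Q+1)\lambda}\qquad\text{on }\R^2\times(-\infty,-t_Q].
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: Very negative times.} Let $\Lambda_0=(\min S)^{-2}$. Take $Q\geq1$ so large that $\kappa:=(Q+1)\lambda-\frac12\geq\Lambda_0+1$, and put $E_Q=\sum_{q\leq Q}e_q$. The lower bound for $\varphi$ gives $|e_q|\leq C|t|^{-(q-1)\lambda}e_1$ for $q\geq2$. Hence, if $t_Q$ is large, then for $t\leq-t_Q$ we have $E_Q\geq\sS$. By Taylor's theorem we also have $|\cP E_Q|\leq C|t|^{-\kappa-1}$.

Let $U$ solve \eqref{pde} with initial value $E_Q$ at a time $t'<-t_Q$. By comparison $U\geq\sS$, so $U$ exists for all $t\in[t',0)$. The potential in \eqref{difference} satisfies $1/(UE_Q)\leq\Lambda_0/|t|$. So a multiple of $|t|^{-\kappa}$ is a barrier, and
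\[
|U-E_Q|\leq C|t|^{-\kappa}\qquad\text{for }t'\leq t\leq-t_Q,
\]
with $C$ independent of $t'$. As long as $|DU-D\sS|\leq1$, Lemma \ref{interior} and \eqref{interpolation} give $|DU-D\sS|\leq C|t|^{-\lambda/2}$. After increasing $t_Q$, this bound therefore persists up to time $-t_Q$.

Letting $t'\to-\infty$ along a sequence, we obtain a radial solution $E\geq\sS$ with bounded gradient which satisfies \eqref{Eexpansion}. It continues to all $t<0$.

The solutions obtained from $Q$ and from a larger $Q'$ differ by $O(|t|^{-\kappa})$. By \eqref{difference}, the supremum of their difference grows between times $t'$ and $t$ by at most the factor $(|t'|/|t|)^{\Lambda_0}$. Since $\kappa>\Lambda_0$, they coincide. Thus \eqref{Eexpansion} holds for all large $Q$, and hence for all $Q$. It shows that $E(0,t)>\sS(0,t)$ for very negative $t$. By the strong maximum principle, $E>\sS$ everywhere.

\textbf{Step 2: Passing the time $t=0$.} On $\R^2\times[-1,0)$ the positive function $v=E-\sS$ satisfies $v_t-a^{ij}(DE)v_{ij}-b\cdot Dv\geq0$, where $|z||b|\leq C_1$. Let $C_2=4+2C_1$. The function
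\[
c\,\big(2-|z|^2-C_2t\big)
\]
is a subsolution of the same operator and is negative for large $|z|$. For small $c>0$ it lies below $v$ at $t=-1$. Hence $v\geq c$ on $\{|z|\leq1\}\times[-1,0)$.

Together with $E\geq\sS$, this gives a positive lower bound for $E$ on $\R^2\times[-1,0)$. So $E$ extends past $t=0$ with bounded gradient, and $E(z,0)\geq\max(a|z|,c')$ for some $c'>0$.

\textbf{Step 3: Positive times.} Here we use that $a>1$. Fix $a_1\in(1,a)$ and put
\[
U_-=\big(a_1^2r^2+c''+2(a_1^2-1)t\big)^{1/2}.
\]
This function is convex in $r$, and $\partial_tU_-=r^{-1}\partial_rU_--1/U_-$. So it is a subsolution of \eqref{pde}. For small $c''>0$ it lies below $E$ at $t=0$. Therefore $E$ exists for all time, and $E\geq U_-\geq r$ for $t\geq0$.

The slope $P=\partial_rE$ vanishes at $r=0$ and satisfies
\[
P_t=\Big(\frac{P_r}{1+P^2}\Big)_r+\frac{P_r}r+\Big(\frac1{E^2}-\frac1{r^2}\Big)P.
\]
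The last coefficient is nonpositive for $t\geq0$, so $\sup|DE|$ does not increase. Finally, $C(1+r^2+4t)^{1/2}$ is a supersolution of \eqref{pde} for every $C>0$, and it lies above $E$ for large $C$.

We have shown that $|DE|\leq C$ and $E\approx(1+|z|^2+|t|)^{1/2}$ on $\R^2\times\R$. Lemma \ref{interior} now gives \eqref{Ebounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{models}]
Let $\cE_t$ be the graph of $E(\cdot,t)$. Then \eqref{curvE} follows from \eqref{curv} and \eqref{Ebounds}. The convergence to $\Sigma$ follows from \eqref{Ebounds} and \eqref{Eexpansion}.
\end{proof}

\section{The Approximate Solution}\label{sec:approx}

With $c_0$ from \eqref{Ebounds}, define
\[
\Lambda=\frac2{c_0^2}+2,\qquad\alpha_0=\frac12+\frac1{8\Lambda+6}.
\]
It is important that $\Lambda$ is fixed before $k$ is chosen. Let $\alpha$ be as in Theorem \ref{classification}. Choose an even integer $k$ such that $k':=2\lambda\alpha k$ is also an even integer, and put
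\[
\beta=\alpha k,\qquad\gamma=2\beta-k=(2\alpha-1)k>0.
\]
Since $(4\Lambda+3)(2\alpha-1)<1$, we may take $k$ so large that
\begin{equation}\label{klarge}
k>(4\Lambda+3)\gamma+2\Lambda+8.
\end{equation}
In particular $1<\beta<k-1$. From now on, constants $C$ and $c$ may depend on $n$, on $\alpha$, on $k$, and on the truncation order $Q$ below.

The singular time will be $T=0$. For $t<0$ define
\[
\rho=d^\beta,\qquad u=t+d^k,\qquad\sigma=(u^2+\rho^4)^{1/4},
\]
\[
s=(|z|^2+\sigma^2)^{1/2},\qquad\delta=(d^2+|t|)^{1/2}.
\]
Thus $\rho$ is the width of the near miss, which takes place when $u=0$. The function $s$ will be the curvature scale, and $\delta$ is the parabolic distance to the singular point. Note that $\rho^{2\lambda}=d^{k'}$.

For small $d$ we have $|D\sigma|\leq Cd^{k-1-\beta}+Cd^{\beta-1}\leq1$ and $|\partial_t\sigma^2|\leq1$. So $s$ changes by at most a bounded factor on a parabolic cylinder of radius $cs$.

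Let $F(z,u,\rho)=\rho\,E(z/\rho,u/\rho^2)$, and define
\begin{equation}\label{Uout}
\Uout(x,t)=F(z,t+d^k,d^\beta).
\end{equation}
At $x=0$ we set $\Uout=\sS$. By \eqref{Ebounds}, $2c_0s\leq\Uout\leq Cs$.

This ansatz neglects diffusion in the $y$-directions. Near the time of the miss the resulting error is harmless. At earlier times it has to be removed to high order, because the instability of $\Sigma$ would amplify it.

\begin{proposition}\label{approx}
For every $Q\geq k$ there are $r_*>0$ and a smooth symmetric function $\Ub$ on $\{\delta\leq r_*,\ t<0\}$, extending smoothly to $t=0$ where $x\neq0$, with the following properties.
\begin{itemize}
\item[(a)] $\Ub\geq c_0s$, $\ |D^l\Ub|\leq C_ls^{1-l}$, and $|\Ub-\Uout|\leq C\delta s$.
\item[(b)] Where $|t|\geq2d^{k-1}$, we have for all $i,l\geq0$
\begin{align*}
|\partial_t^iD^l(\Ub-\sS)|&\leq C_{il}\,\delta^{1/2}s^{1-l}|t|^{-i},\\
|\partial_t^iD^l\cP\Ub|&\leq C_{il}\,\delta^Qs^{-1-l}|t|^{-i}.
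\end{align*}
\item[(c)] Where $|t|\leq2d^{k-1}$, we have $|\cP\Ub|\leq Cd^{-1-\gamma}$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1: The error of $\Uout$.} By \eqref{Ebounds},
\[
|D_z^l\partial_u^i(\rho\partial_\rho)^jF|\leq Cs^{1-l-2i}.
\]
Also $|D^l\log\rho|\leq Cd^{-l}$ and $|D^lu|\leq Cd^{k-l}$ for $l\geq1$. So an $x$-derivative of \eqref{Uout} costs a factor $C/s$ when it falls on the first argument of $F$, and otherwise it costs at most $C(d^{-1}+d^{k-1}s^{-2})$.

Where $|t|\leq4d^{k-1}$ we have $d^{k-1}\leq d^\beta\leq s\leq Cd$, and so
\[
d^{-1}+d^{k-1}s^{-2}\leq C\min\big(s^{-1},d^{-1-\gamma}\big).
\]
For fixed $\rho$, the function $F$ solves \eqref{pde} in the variables $(z,u)$. Every term of $\cP\Uout$ therefore contains a derivative of the second kind. We conclude that
\begin{equation}\label{outerror}
|D^l\Uout|\leq Cs^{1-l},\qquad|\cP\Uout|\leq Cd^{-1-\gamma}\qquad\text{where }|t|\leq4d^{k-1}.
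\end{equation}

\textbf{Step 2: A formal solution.} Let $\cV^\nu_{pq}$ be the space of sums
\[
\sum_{j=0}^{(pk+qk')/2}|y|^{pk+qk'-2j}\,h_j(z,t),\qquad h_j\in\cH^{\nu-2p-2q\lambda+2j}\text{ radial}.
\]
These are polynomials in $y$. We construct a formal solution $\sum_{p,q\geq0}\eta_1^p\eta_2^qU_{pq}$ of \eqref{pde}, with $U_{00}=\sS$ and $U_{pq}\in\cV^1_{pq}$, whose coefficients $h_{pqj}$ satisfy
\begin{equation}\label{leading}
h_{pq0}=\frac1{p!}\,\partial_t^pe_q.
\end{equation}
By \eqref{timederivatives}, this function has the required degree.

On functions of $(z,y,t)$ the linearization of $\cP$ at $\sS$ is $\cJ-\Delta_y$. So the coefficient of $\eta_1^p\eta_2^q$ in the equation reads $(\cJ-\Delta_y)U_{pq}=f_{pq}$, where $f_{pq}$ is a polynomial in the earlier terms and their spatial derivatives. Derivatives in $y$ occur in contracted pairs, and each pair lowers the power of $|y|$ by two. Counting degrees gives $f_{pq}\in\cV^{-1}_{pq}$. Comparing powers of $|y|$, we have to solve
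\[
\cJ h_{pq0}=f_{pq0},\qquad\cJ h_{pqj}=f_{pqj}+c_{pqj}\,h_{pq,j-1}\quad(j\geq1),
\]
where the constants $c_{pqj}$ come from $\Delta_y$.

No $y$-derivative contributes to the equations with $j=0$. They say precisely that $\sum\eta_1^p\eta_2^qh_{pq0}$ is a formal solution in the variables $(z,t)$. This holds for the choice \eqref{leading}, which is the Taylor expansion of the formal solution $\sum\eta_2^qe_q(z,t+\eta_1)$. The equations with $j\geq1$ are solved one after another by Lemma \ref{linear}(ii). Define
\[
\Uin=\sum_{p+q\leq Q}U_{pq}.
\]

\textbf{Step 3: Estimates for $\Uin$.} We work in $\cZ=\{|t|\geq\frac12d^{k-1}\}$, with $\delta$ small. There
\[
s^2\approx|z|^2+|t|,\qquad c\,\delta^{k-1}\leq|t|\leq Cs^2,\qquad s\leq C\delta.
\]
In particular, the logarithms and the factors $\langle Z\rangle^\varepsilon$ in the definition of $\cH^\nu$ cost only an arbitrarily small negative power of $\delta$. Since $k'>\lambda k$ and $\lambda>1$, we also have
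\[
\frac{\delta^{k'}}{s^{2\lambda}}\leq\Big(\frac{\delta^k}{s^2}\Big)^\lambda\leq\frac{\delta^k}{s^2}\leq C\delta.
\]
Therefore the $j$-th term $f$ of any element of $\cV^1_{pq}$, with $p+q\geq1$, satisfies
\begin{equation}\label{term}
|\partial_t^iD^lf|\leq C_\varepsilon\,\delta^{-\varepsilon}s^{1-l}|t|^{-i}\Big(\frac s\delta\Big)^{2j}\Big(\frac{\delta^k}{s^2}\Big)^{p+q}.
\end{equation}
So $U_{pq}$ has size $s\,\delta^{p+q-\varepsilon}$, with corresponding bounds on its derivatives. This gives the first estimate in (b) for $\Uin$.

The function $\eta\mapsto\cP\big(\sum_{p+q\leq Q}\eta^{p+q}U_{pq}\big)$ vanishes at $\eta=0$ together with its first $Q$ derivatives. Taylor's theorem on $[0,1]$ and \eqref{term}, with $\varepsilon=1/(Q+1)$, give the second estimate in (b) for $\Uin$.

We next compare $\Uin$ with $\Uout$. In $\cZ$ we have $\rho^2\leq d^k\leq2d|t|$. Apply first \eqref{Eexpansion}, and then Taylor's theorem in time with \eqref{timederivatives}. This gives
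\begin{align*}
\Uout&=\sum_{q\leq Q}d^{qk'}e_q(z,t+d^k)+O(s\delta^Q)\\
&=\sum_{p+q\leq Q}\big(|y|^2+|z|^2\big)^{(pk+qk')/2}h_{pq0}+O(s\delta^Q).
\end{align*}
The $(p,q)$ term of the last sum belongs to $\cV^1_{pq}$, and its part with $j=0$ is the same as that of $U_{pq}$. Up to $O(s\delta^Q)$, the difference $\Uin-\Uout$ thus consists of terms with $j\geq1$ and $p+q\geq1$. By \eqref{term},
\begin{equation}\label{matching}
|\Uin-\Uout|\leq Cs\,\delta^{k-3}\qquad\text{in }\cZ.
\end{equation}

\textbf{Step 4: Gluing.} Let $\chi_0\colon[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\chi=\chi_0(|t|/d^{k-1})$ and
\[
\Ub=\chi\,\Uin+(1-\chi)\,\Uout.
\]
In the transition region $d^{k-1}\leq|t|\leq2d^{k-1}$ we have
\[
\delta\approx d,\qquad cd^{(k-1)/2}\leq s\leq Cd,\qquad|D^l\chi|\leq Cs^{-l},\qquad|\partial_t\chi|\leq Cd^{1-k}.
\]
Now (a) and (b) follow from Steps 1 and 3 if $r_*$ is small. By \eqref{outerror}, it remains to prove (c) in the transition region.

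There, \eqref{matching} and \eqref{interpolation} give $|D^l(\Uin-\Uout)|\leq Cs^{1-l}d^{(k-3)/2}$ for $l\leq2$. Since $\cP$ is linear in the time derivative,
\[
\big|\cP\Ub-\chi\cP\Uin-(1-\chi)\cP\Uout\big|\leq Cd^{1-k}\,s\,d^{k-3}+Cs^{-1}d^{(k-3)/2}\leq Cd^{-1}.
\]
Together with \eqref{outerror} and $|\cP\Uin|\leq Cd^Q/s\leq C$, this proves (c).
\end{proof}

\section{The Closed Flow and Its Blow-up Limits}\label{sec:exact}

We use the rescaled variables $X=(Z,Y)=x/|t|^{1/2}$ and $\tau=-\log|t|$. In these variables the linearization at $\Sigma\times\R^{n-3}$ is
\[
\bL=L+\Delta_Y-\tfrac12Y\cdot D_Y.
\]
On symmetric functions in $L^2(e^{-|Y|^2/4}\,dY\,d\mathfrak m)$ it is self-adjoint and bounded above, with discrete spectrum. We write $\|\cdot\|$ for the norm of this space.

Choose $K$ with
\begin{equation}\label{K}
1\leq K-\Lambda(k+2\gamma)-\beta\leq2
\end{equation}
such that $-N$ is not an eigenvalue of $\bL$, where
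\[
N:=\frac K2-\Lambda-\frac12>1.
\]
Fix an integer $Q\geq\max(K+k,\,3N+3)$, and let $\Ub$ be given by Proposition \ref{approx}.

Three more constants will be chosen, in this order: $R$ large, $r_0<r_*/4$ small, and $t_0<0$ close to zero. Constants $C$ will not depend on $r_0$ or $t_0$ until these have been fixed.

\subsection{A Barrier}
For $x\neq0$ define
\[
G=\frac1{\sigma^2-u}=\frac{\sigma^2+u}{\rho^4},\qquad W=d^KG^\Lambda.
\]
The function $G$ is chosen so that $\partial_t\log G=\sigma^{-2}$. Up to a constant, this bounds the rate at which perturbations can grow.

\begin{lemma}\label{barrier}
If $R$ is large and $r_0$ is small, then the following hold in $\Omega=\{R|t|^{1/2}\leq d\leq r_0\}$.
\begin{itemize}
\item[(i)] $W\leq Cd\sigma$.
\item[(ii)] $|\cP\Ub|\leq W/\sigma^2$.
\item[(iii)] If $0\leq(a^{ij})\leq I$, $|b|\leq C(n)|D^2\Ub|$ and $V\leq2/\Ub^2$, then
\[
W_t-a^{ij}W_{ij}-b\cdot DW-VW\geq W/\sigma^2.
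\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $u\leq0$, then $G\leq\rho^{-2}$. If $u>0$, then $u<d^k$ and $G\leq3d^k/\rho^4$. In both cases $G\leq3d^{-k-2\gamma}$. By \eqref{K}, $W\leq Cd^{\beta+1}\leq Cd\sigma$.

(ii) We always have $G\geq1/(2\sigma^2)$, so $W/\sigma^2\geq d^K$. Where $|t|\geq2d^{k-1}$, Proposition \ref{approx}(b) and $\delta\leq2d$ give $|\cP\Ub|\leq Cd^{Q-k/2}\leq d^K$.

Where $|t|\leq2d^{k-1}$ we have $\sigma^2\leq4d^{k-1}$, and so $W/\sigma^2\geq c\,d^{K-(\Lambda+1)(k-1)}$. By \eqref{K} and \eqref{klarge},
\[
K-(\Lambda+1)(k-1)\leq\Lambda(1+2\gamma)+\frac\gamma2+3-\frac k2<-1-\gamma.
\]
So the claim follows from Proposition \ref{approx}(c) when $r_0$ is small.

(iii) We have $\log G=\operatorname{arsinh}(u/\rho^2)-2\log\rho$. Hence $\partial_u\log G=\sigma^{-2}$, and $|\partial_u^i(\rho\partial_\rho)^j\log G|\leq C\sigma^{-2i}$ for $1\leq i+j\leq2$. With $\vartheta=d^{-1}+d^{k-1}\sigma^{-2}$, the chain rule gives
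\[
W_t=\Lambda W/\sigma^2,\qquad|DW|\leq C\vartheta W,\qquad|D^2W|\leq C\vartheta^2W.
\]
By Proposition \ref{approx}(a), $|b|\leq C/\sigma$ and $V\leq2/(c_0\sigma)^2$. So the expression in (iii) is at least
\[
\big(\Lambda-2c_0^{-2}-C\sigma\vartheta-C\sigma^2\vartheta^2\big)\,W/\sigma^2,
\]
with $C$ independent of $R$. Since $d^{2\beta}\leq\sigma^2\leq|t|+2d^k$, we have in $\Omega$
\[
\sigma\vartheta\leq R^{-1}+2d^{k/2-1}+d^{k-1-\beta}.
\]
This is as small as we like, and $\Lambda-2c_0^{-2}=2$.
\end{proof}

\subsection{Choosing the Initial Sphere}
Let $\Pi$ be the orthogonal projection onto the finite dimensional space $\mathcal U$ spanned by the eigenfunctions of $\bL$ with eigenvalue greater than $-N$. Let $\Pi^\perp=1-\Pi$. By density, there is a linear map $\iota$ from $\mathcal U$ to the smooth, compactly supported, symmetric functions such that
\[
\Pi\iota\omega=\omega,\qquad\|\Pi^\perp\iota\omega\|\leq\tfrac14\|\omega\|.
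\]
Fix $R$ so large that Lemma \ref{barrier} holds and every $\iota\omega$ is supported in $\{|X|<R\}$.

Let $\zeta\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $\omega\in\mathcal U$ with $\|\omega\|\leq1$, put
\[
U_0=\Ub(\cdot,t_0)+|t_0|^{N+1/2}(\iota\omega)\big(x/|t_0|^{1/2}\big),
\]
and
\[
M^\omega_{t_0}=\Big\{|\xi|^2=\zeta(d/r_0)\,U_0^2+\big(1-\zeta(d/r_0)\big)(16r_0^2-d^2)\Big\}.
\]
The right-hand side is positive exactly on the ball $\{d<4r_0\}$ and vanishes to first order on its boundary. So $M^\omega_{t_0}$ is a smoothly embedded $n$-sphere. Its area ratios are bounded independently of $t_0$ and $\omega$, because $|DU_0|\leq C$. Its flow $M^\omega_t$ is invariant under $O(2)\times O(2)\times O(n-3)$.

As $t_0\to0$, the spheres $M^\omega_{t_0}$ converge smoothly in $\{x\neq0\}$ to a limit independent of $\omega$. Lemma \ref{pseudolocality} therefore gives the following, uniformly in $\omega$ and in those $t\in[t_0,0)$ up to which the flow is smooth.
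\begin{itemize}
\item[($*$)] For $|t_0|$ small, $M_t^\omega$ has uniformly bounded curvature in $\{d\geq r_0/2\}$. Over $\{r_0/2\leq d\leq2r_0\}$ it is the graph of a function $U$, and there $U-\Ub\to0$ smoothly as $t_0\to0$.
\end{itemize}

Whenever $M^\omega_t\cap\{d\leq r_0\}$ is the graph of a function $U$, we write
\[
v(X,\tau)=|t|^{-1/2}(U-\Ub),\qquad w=\zeta(|X|/\tau)\,v.
\]
Call $t_1\in[t_0,0)$ \emph{good} for $\omega$ if on all of $[t_0,t_1]$ the flow is smooth, is such a graph, and satisfies
\begin{gather}
|U-\Ub|\leq\tfrac12\Ub,\qquad|DU-D\Ub|\leq1\qquad\text{for }d\leq r_0,\label{good1}\\
\|\Pi w\|\leq e^{-N\tau},\qquad\|\Pi^\perp w\|\leq e^{-N\tau}.\label{good2}
\end{gather}
At $\tau_0=-\log|t_0|$ we have $w=e^{-N\tau_0}\iota\omega$. So $t_0$ itself is good when $|t_0|$ is small.

\begin{lemma}\label{improve}
If $r_0$ and then $|t_0|$ are small enough, the following hold at all good times.
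\begin{itemize}
\item[(i)] For $d\leq r_0$ we have
\[
|U-\Ub|\leq C\delta s\leq\tfrac14\Ub,\qquad|DU-D\Ub|\leq\tfrac12,\qquad|D^lU|\leq C_ls^{1-l}.
\]
\item[(ii)] $\|\Pi^\perp w\|\leq\frac12e^{-N\tau}$.
\item[(iii)] If $\|\Pi w\|=e^{-N\tau}$, then $\frac d{d\tau}\big(e^{2N\tau}\|\Pi w\|^2\big)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $|t_0|$ small, the set $\{|X|\leq4\tau\}$ lies in the region of Proposition \ref{approx}(b). On this set $\delta\leq5\tau e^{-\tau/2}$. Since $Q\geq3N+3$, the rescaled error $|t|^{1/2}\cP\Ub$ and its derivatives are $O(e^{-(N+1)\tau})$ there. On the same set $G\approx1/|t|$, so that
\begin{equation}\label{Wcore}
W\approx|t|^{N+1/2}|X|^K.
\end{equation}

\textbf{Step 1: The region $|X|\leq R$.} By \eqref{difference} and \eqref{good1}, the function $v$ satisfies on $\{|X|\leq2R\}$ a uniformly parabolic linear equation with bounded coefficients and right-hand side $O(e^{-(N+1)\tau})$. Its initial values are $O(e^{-N\tau_0})$. By \eqref{good2}, its $L^2$ norm there is $O(e^{-N\tau})$. The local maximum estimate \cite[Chapter VII]{Lie} gives
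\begin{equation}\label{core}
|v|\leq Ce^{-N\tau}\qquad\text{for }|X|\leq R.
\end{equation}

\textbf{Step 2: The region $\Omega$.} We check $U-\Ub$ on the parabolic boundary of $\Omega\cap\{t\geq t_0\}$. It vanishes at $t=t_0$. On $|X|=R$ it is bounded in absolute value by $CW$, by \eqref{Wcore} and \eqref{core}. On $d=r_0$ it is bounded by $r_0^K\leq W$ if $|t_0|$ is small, by ($*$).

By \eqref{good1}, the coefficients of \eqref{difference} satisfy the hypotheses of Lemma \ref{barrier}(iii). So Lemma \ref{barrier}(ii) and the maximum principle give
\begin{equation}\label{outside}
|U-\Ub|\leq CW\qquad\text{in }\Omega.
\end{equation}

From \eqref{core}, \eqref{outside}, Lemma \ref{barrier}(i) and ($*$), we get $|U-\Ub|\leq C\delta s$ for $d\leq2r_0$. Lemma \ref{interior}, on cylinders of radius $cs$, gives $|D^lU|\leq C_ls^{1-l}$ for $d\leq r_0$. Then \eqref{interpolation} gives $|DU-D\Ub|\leq C\delta^{1/2}$. These constants do not depend on $r_0$, and $\delta\leq2r_0$ for $d\leq r_0$ when $|t_0|$ is small. So (i) holds once $r_0$ is small.

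\textbf{Step 3: The equation for $w$.} By \eqref{Wcore}--\eqref{outside}, $|v|\leq Ce^{-N\tau}\langle X\rangle^K$ for $|X|\leq4\tau$. Apply Schauder estimates to \eqref{difference} on cylinders of radius $c|t|^{1/2}$, using the smooth initial values when a cylinder reaches $t_0$. We obtain
\[
|v|+|Dv|+|D^2v|\leq Ce^{-N\tau}\langle X\rangle^K\qquad\text{for }|X|\leq3\tau.
\]
By this estimate and Proposition \ref{approx}(b), the coefficients of the rescaled form of \eqref{difference} differ from those of $\partial_\tau-\bL$ by $O(e^{-\tau/8})$ on $\{|X|\leq3\tau\}$.

The terms in which derivatives fall on the cutoff are supported in $\{|X|\geq2\tau\}$. Because of the Gaussian weight, their norm is $O(e^{-\tau^2/4})$. Since $\|\langle X\rangle^K\|<\infty$, we conclude that
\[
\|w_\tau-\bL w\|\leq Ce^{-(N+1/8)\tau}.
\]

Let $\kappa>0$ be the distance from $-N$ to the spectrum of $\bL$. Put $f_+=e^{2N\tau}\|\Pi w\|^2$ and $f_-=e^{2N\tau}\|\Pi^\perp w\|^2$. Both are at most $1$, so
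\[
f_+'\geq2\kappa f_+-Ce^{-\tau/8},\qquad f_-'\leq-2\kappa f_-+Ce^{-\tau/8}.
\]
Since $f_-(\tau_0)\leq\frac1{16}$, statements (ii) and (iii) follow when $\tau_0$ is large.
\end{proof}

We now fix $r_0$ and $t_0$ as in Lemma \ref{improve}.

\begin{proposition}\label{trapped}
For some $\omega$, every time in $[t_0,0)$ is good.
\end{proposition}

\begin{proof}
Suppose not, and let $t(\omega)<0$ be the supremum of the good times for $\omega$. By Lemma \ref{improve}(i) and ($*$), the curvature is bounded up to $t(\omega)$. So the flow is smooth slightly beyond $t(\omega)$, and $t(\omega)$ is good.

By Lemma \ref{improve}, all inequalities in \eqref{good1} and \eqref{good2} are strict at good times, except possibly $f_+\leq1$. Hence $f_+=1$ at $t(\omega)$. By Lemma \ref{improve}(iii), $f_+<1$ at all earlier times, and $f_+$ crosses the value $1$ transversally at $t(\omega)$. Smooth flows depend continuously on their initial data, so $t(\omega)$ is a continuous function of $\omega$. It equals $t_0$ when $\|\omega\|=1$.

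The map which sends $\omega$ to the value of $e^{N\tau}\Pi w$ at time $t(\omega)$ is therefore a continuous retraction of the closed unit ball of $\mathcal U$ onto its boundary. No such map exists.
\end{proof}

\subsection{The Blow-up Limits}

\begin{proof}[Proof of Theorem \ref{classification}]
Let $M_t$, $t_0\leq t<0$, be the flow given by Proposition \ref{trapped}. By ($*$), its curvature is bounded in $\{d\geq r_0/2\}$. For $d\leq r_0$, Lemma \ref{improve}(i), Proposition \ref{approx}(a) and \eqref{curv} give
\begin{equation}\label{final}
U=\big(1+O(\delta)\big)\,F(z,t+d^k,d^\beta),\qquad|A|\approx s^{-1}.
\end{equation}
Since $s\geq d^\beta$ and $U(0,t)\approx|t|^{1/2}$, the first singular time is $T=0$ and the origin is the only singular point.

If $d^k\leq|t|/2$, then $\sigma^2\geq|t|/2$. Otherwise $\sigma\geq d^\beta\geq(|t|/2)^\alpha$. So $s\geq c|t|^\alpha$ everywhere. At points with $z=0$ and $|y|^k=|t|$ we have $s=|t|^\alpha$. Hence $\max_{M_t}|A|\approx|t|^{-\alpha}$.

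Now consider a convergent sequence \eqref{rescale}, with $p_i=(\xi_i,z_i,y_i)$. A subscript $i$ will denote evaluation at $(z_i,y_i,t_i)$, and we pass to subsequences freely. Suppose first that $p_i$ stays away from the origin, or that $s_i/r_i\to\infty$. Then near $p_i$ the flow is a single smooth sheet on a scale much larger than $r_i$, and we are in Case (1).

Otherwise $s_i\leq Cr_i$. Then $|\xi_i|$, $|z_i|$ and $\rho_i$ are $O(r_i)$, and $|t_i+d_i^k|=O(r_i^2)$. In particular $\delta_i\to0$. At the cost of translating the limit in space and time, we may center the rescaling at the point $(0,0,y_i)$ and the time $-d_i^k$. So we write
\[
z=r_iz',\qquad y=y_i+r_iy',\qquad t=-d_i^k+r_i^2t',
\]
and we may assume that $\rho_i/r_i\to\rho_\infty\in[0,\infty)$.

For bounded $(z',y')$ we have $|d-d_i|\leq Cr_i$. Since $\beta>1$, and since $d_i^{k-1}=o(\rho_i)=o(r_i)$,
\[
|d^\beta-d_i^\beta|=o(r_i),\qquad|d^k-d_i^k|\leq C(d_i+r_i)^{k-1}r_i=o(r_i^2).
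\]
By \eqref{final} and the scaling of $F$,
\[
r_i^{-1}U=\big(1+o(1)\big)\,F\big(z',\,t'+o(1),\,\rho_\infty+o(1)\big),
\]
locally uniformly. Thus the dependence on $y'$ disappears in the limit. In both cases below the convergence is smooth, by Lemma \ref{improve}(i).

If $\rho_\infty=0$, then by \eqref{Eexpansion} the right-hand side converges to $\sS(z',t')$ for all $t'<0$. This is Case (2).

If $\rho_\infty>0$, it converges to $\rho_\infty E(z'/\rho_\infty,t'/\rho_\infty^2)$. The rescaled flows are defined until the time $d_i^k/r_i^2\approx d_i^{-\gamma}$, which tends to infinity. This is Case (3).

Case (1) occurs at every regular point. Case (2) occurs for $z_i=0$, $y_i=0$ and $r_i=|t_i|^{1/2}$. Case (3) occurs for $z_i=0$, $0\neq y_i\to0$, $t_i=-|y_i|^k$ and $r_i=|y_i|^\beta$.
\end{proof}

\section{Appendix}\label{appendix}

Here we construct the shrinker by shooting from the axis, in the spirit of \cite{AIV}. Solutions which start close to the origin wind many times around the Clifford cone, and this lets us choose the side on which they end.

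\begin{proof}[Proof of Proposition \ref{shrinker}]
For $h>0$, let $S_h$ be the even solution of \eqref{ode} with $S_h(0)=h$. It is smooth and depends continuously on $h$. Put
\[
p=\frac Sr-1,\qquad P=S',\qquad q=S'-\frac Sr.
\]
Then \eqref{ode} becomes
\begin{equation}\label{system}
rp'=q,\qquad rP'=(1+P^2)\Big(\frac1{1+p}-P+\frac{r^2q}2\Big).
\end{equation}
The cone is the constant solution $p=q=0$. By uniqueness, no $S_h$ passes through this point.

\textbf{Step 1: The minimal profile.} The function $h^{-1}S_h(hr)$ solves \eqref{system} with $r^2q/2$ replaced by $h^2r^2q/2$. As $h\to0$, it converges on compact intervals to the solution of the system without this term which has value $1$ at $r=0$. This is Alencar's profile. Along it,
\[
r\frac d{dr}\Big(\int_1^P\frac{\pi-1}{1+\pi^2}\,d\pi+p-\log(1+p)\Big)=-(P-1)^2-\frac{p^2}{1+p},
\]
where $\pi$ is the variable of integration. The function in parentheses is nonnegative and proper on $\{p>-1\}$, and it vanishes only at $(p,P)=(0,1)$. So this profile exists for all $r$, and $(p,q)\to0$ as $r\to\infty$.

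\textbf{Step 2: Winding.} Without the term $r^2q/2$, the linearization of \eqref{system} at $p=q=0$ is
\[
rp'=q,\qquad rq'=-4p-3q.
\]
Its eigenvalues are $(-3\pm i\sqrt7)/2$. So in a suitable real-linear complex coordinate $\psi=\psi(p,q)$, for $r\leq10$ and small $|\psi|$, the full system reads
\[
r\psi'=\tfrac12(-3+i\sqrt7)\,\psi+O\big((|\psi|+r^2)|\psi|\big).
\]
Hence there are $\varepsilon,r_1>0$ such that, while $|\psi|\leq\varepsilon$ and $r\leq r_1$, the modulus $|\psi|$ decreases and $r(\arg\psi)'\geq1$. After decreasing $\varepsilon$, every solution with $|\psi(r_1)|\leq\varepsilon$ exists on $[r_1,10]$, and its argument changes there by a bounded amount.

By Step 1 there is $r_2$ such that, for $S_h$, the value $\psi(hr_2)$ converges as $h\to0$ to a nonzero number of modulus less than $\varepsilon$. So for small $h$ the solution $S_h$ is defined and positive on $[0,10]$, and its argument increases by at least $\log(1/h)-C$ on $[hr_2,10]$.

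In particular $B:=rq=rS'-S$ changes sign. Moreover, as $h\to0$, the nonzero point $(p,B)|_{r=10}$ winds infinitely often around the origin. So there is an interval $[h_1,h_2]$ of small values of $h$ on which this point crosses the sector $\{|B|\leq p\}$ from one edge to the other.

\textbf{Step 3: Staying in the sector.} By \eqref{system},
\[
p'=\frac B{r^2},\qquad B'=(1+P^2)\Big(\Big(\frac r2-\frac1r\Big)B-\frac{p(2+p)}{1+p}\Big).
\]
Let $r\geq10$. While a solution is in the sector, $|p'|\leq p/r^2$. So $p$ stays between two positive constants and $P$ stays bounded, and the solution can be continued.

On the edge $B=p$ we have $B'\geq2p>p'$. On the edge $B=-p$ we have $B'\leq-4p<-p'$. So solutions leave the sector transversally through both edges. The sets of $h\in[h_1,h_2]$ for which the first exit is through the upper edge, or through the lower edge, are therefore disjoint and relatively open. Each of them contains an endpoint of $[h_1,h_2]$. By connectedness, some $h$ belongs to neither.

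For this $h$, the solution stays in the sector for all $r\geq10$. Then $S'$ and $B$ are bounded, and $p$ converges to a positive limit. So $S/r\to a>1$.
\end{proof}

\end{document}
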